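\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}[1]{\langle #1\rangle}

\title{Failure of the Liouville Type Theorem for Weak Solutions to Stationary Navier-Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct non-zero weak solutions to the unforced stationary Navier-Stokes system in $\R^3$ that belong to $L_p$ for some $p>2$, are arbitrarily small in $BMO^{-1}$, and are smooth outside a compact set of dimension less than one. In $L_p\cap VMO^{-1}$ with $2\le p<6$, the Liouville property holds if and only if $p>2$.
\end{abstract}

\section{Introduction}

The Liouville problem for the system
\begin{equation}\label{nse}
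\dv(u\otimes u)-\Delta u+\nabla\pi=0,\qquad \dv u=0
\end{equation}
in $\R^3$ asks whether a steady flow that decays at infinity can exist without a force. A smooth solution is zero if $u\in L_{9/2}$, see Galdi \cite{Galdi}. Seregin \cite{Seregin} reached the same conclusion for $u\in L_6\cap BMO^{-1}$. Here, a solenoidal field is in $BMO^{-1}$ if $u=\dv d$ with a skew symmetric $d\in BMO$, and its norm is the infimum of $\|d\|_{BMO}$. It is in $VMO^{-1}$ if $d$ can be taken in the closure of $C_0^\infty$ in $BMO$.

We study this problem for \emph{weak solutions}. These are solenoidal fields $u\in L_{2,\rm loc}$ such that
\begin{equation}\label{weak}
\int_{\R^3}\big(u\cdot\Delta\varphi+u\otimes u:\nabla\varphi\big)dx=0
\end{equation}
for all solenoidal $\varphi\in C_0^\infty(\R^3)$. Weak solutions in $L_p(\R^3)$ vanish when $3\le p\le 9/2$, see \cite{CJL}.

For $p<3$, the known examples come from convex integration, following the time-dependent construction of \cite{BV}. Luo \cite{Luo} found non-trivial periodic stationary solutions in dimensions four and higher. Dimension three is borderline for this method. There, Cheskidov and Luo \cite{CL} obtained a periodic solution in $L_2$, and theirs is the result closest to ours. Stationary solutions in $BMO^{-1}$ or in Besov spaces of negative order appear in \cite{LR}, \cite{Fujii}, and \cite{CH}, with a generalised meaning of the non-linear term. We know of no earlier three-dimensional example in $L_p$ with $p>2$, and of none with small scaled energy
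$$E(u)=\sup_{x_0\in\R^3,\,r>0}\ \frac1r\int_{B(x_0,r)}|u|^2dx .$$

\begin{theorem}\label{main}
{\rm (A)} For every $\delta>0$, there exist a compact set $K\subset\R^3$ of Hausdorff dimension $\kappa<1$ and a non-zero weak solution $u$ to \eqref{nse} with the following properties:
\begin{itemize}
\item[\rm(i)] $u$ is smooth in $\R^3\setminus K$, $|u(x)|\le C/{\rm dist}(x,K)$, and $u(x)=O(|x|^{-2})$ as $|x|\to\infty$;
\item[\rm(ii)] $u\in L_p(\R^3)$ for $\frac32<p<3-\kappa$, $\nabla u\in L_q(\R^3)$ for $1<q<\frac{3-\kappa}2$, and $u\in H^s(\R^3)$ for $0\le s<\frac{1-\kappa}2$;
\item[\rm(iii)] $E(u)+\|u\|_{BMO^{-1}}<\delta$.
\end{itemize}

\noindent
{\rm (B)} Let $2<p<6$ and let $u\in L_p(\R^3)\cap BMO^{-1}$ be a weak solution. If $u\in VMO^{-1}$, or if $\|u\|_{BMO^{-1}}$ is below a positive constant depending only on $p$, then $u=0$.

\smallskip\noindent
{\rm (C)} For every $\delta>0$, there is a non-zero weak solution $u\in L_2(\R^3)\cap VMO^{-1}$ that satisfies {\rm(iii)}.
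\end{theorem}

So, for weak solutions, neither $u\in BMO^{-1}$ nor smallness of the scaled energy implies triviality or regularity, even if the singular set has dimension less than one. By (B), the dimension $\kappa$ in (A) has to approach one as $\delta\to0$.

There is also a consequence for the Cauchy problem. Our fields are time-independent mild solutions, and they are unbounded, since otherwise Galdi's theorem would apply. Hence they differ from the Koch-Tataru solutions \cite{KT} with the same small data. Uniqueness therefore fails for small mild solutions in $C([0,T];L_2\cap VMO^{-1})$. Non-uniqueness of smooth solutions with large $BMO^{-1}$ data was proved in \cite{CP}.

Let us explain the construction. A shear stress of size $\sigma$, placed in a tube of radius $h$, drives a parallel flow that decays like the inverse distance to the tube. This flow carries a momentum flux of order $\sigma^2\log(1/h)$, which greatly exceeds $\sigma$ if the tube is thin. We supply the required shear stress by many small copies of the whole configuration, with suitable amplitudes. Because of the gain, the ratios of these copies add up to less than one, and this is the inequality $\kappa<1$.

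Parallel flows in disjoint tubes are the Mikado flows of \cite{DS}. The logarithmic gain in this problem goes back to the viscous eddies of \cite{CL}. Self-similar singular sets were used in \cite{Scheffer} for the Navier-Stokes inequality. The new point is that the Reynolds number is kept small at every scale. All remaining errors can then be removed exactly, by one fixed point argument on the whole tree of copies, while the ratio of consecutive scales stays fixed. This turns the logarithmic gain into a power.

Our solutions have infinite Dirichlet integral. The classical problem for smooth solutions with $\nabla u\in L_2$ is not settled here, nor is the case of $p$ close to three. For progress on the classical problem after \cite{Seregin}, we refer to \cite{CW}, \cite{CY}, \cite{Wu}, and \cite{KTW}.

\section{Proof of Main Result}

\subsection{The Stokes Operator}

We write $B(r)=B(0,r)$, $\la x=1+|x|$, and $\|\cdot\|_q$ for the norm in $L_q(\R^3)$. The letter $c$ denotes absolute constants. The spaces of symmetric and of trace free symmetric matrices are $\mathbb S$ and $\mathbb S_0$, with the Euclidean norm, and $F^\circ$ is the trace free part of $F$.

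Let $\mathbb P$ be the Leray projector. For an $\mathbb S$-valued function $F$, put
$$TF(x)=\Delta^{-1}\mathbb P\dv F(x)=\int_{\R^3}k(x-x')F(x')dx' .$$
The kernel $k$ is homogeneous of degree $-2$ and smooth away from the origin, and $k(x)$ annihilates the identity matrix. If $F\in L_1$, then $TF\in L_{1,\rm loc}$ is solenoidal and $\int(TF\cdot\Delta\varphi+F:\nabla\varphi)dx=0$ for solenoidal $\varphi\in C_0^\infty$. So it suffices to find $u\in L_2$ with
\begin{equation}\label{int}
u=T(u\otimes u).
\end{equation}
We use the norms
$$[F]=\|F\|_1+\|F\|_{3/2},\qquad \|z\|_*=\|z\|_2+\|z\|_3+\|\nabla z\|_{3/2}.$$
By the Hardy-Littlewood-Sobolev and Calder\'on-Zygmund inequalities,
\begin{equation}\label{CZ}
\|TF\|_*\le c[F].
\end{equation}

\begin{lemma}\label{pot}
If $[F]\le a$ and $|F(x)|\le b\la x^{-4}$, then
$$\int_{\R^3}\frac{|F(x')|}{|x-x'|^2}dx'\le c\big(a+\sqrt{ab}\,\big)\la x^{-2}.$$
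\end{lemma}

\begin{proof}
The region $|x-x'|\ge\la x/2$ contributes at most $4a\la x^{-2}$. In its complement, $|F|\le 16b\la x^{-4}$. Splitting the complement at $|x-x'|=t$ and using H\"older's inequality, we bound its contribution by $c(tb\la x^{-4}+a/t)$. It remains to minimise over $t$.
\end{proof}

\subsection{Amplification of a Stress}

\begin{lemma}\label{block}
Let $0<\varepsilon<1$. There exist $h\in(0,1/8)$ and a union $Y\subset B(1/2)$ of six cylinders of radius $h$ with the following property. For each $P\in\mathbb S_0$ with $|P|\le2\varepsilon$, there are a smooth vector field $w_P$ supported in $B(1/2)$ and a smooth $\mathbb S_0$-valued function $R_P$ supported in $Y$. They depend continuously on $P$ in the uniform norm, and
\begin{gather}
\Big(\int_{\R^3}w_P\otimes w_P\,dx\Big)^\circ=P,\qquad E(w_P)\le c\varepsilon,\qquad |R_P|\le H:=c\varepsilon^2h^{-2},\label{b1}\\
\|T(w_P\otimes w_P+R_P)-w_P\|_*\le c\varepsilon,\label{b2}\\
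\big\||w_P|\,|z|\big\|_{3/2}\le c\varepsilon^2\|z\|_*\quad\text{for all }z.\label{b3}
\end{gather}
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_6$ be the vectors $(1,\pm1,0)/\sqrt2$, $(0,1,\pm1)/\sqrt2$, and $(\pm1,0,1)/\sqrt2$. The matrices $e_j\otimes e_j$ form a basis of $\mathbb S$, and their sum is twice the identity. Adding the same multiple of $\varepsilon$ to all coordinates of $P$ in this basis, we get affine functions $t_j(P)$ with
$$P=\Big(\sum_jt_j(P)\,e_j\otimes e_j\Big)^\circ,\qquad 0\le t_j(P)\le c\varepsilon .$$

Fix six disjoint congruent cylinders $Z_j\Subset B(1/2)$ with axes parallel to $e_j$. In suitable orthonormal coordinates $(y,s)\in\R^2\times\R$, we have $Z_j=\{|y|<r_0,\ |s|<r_0\}$, where $r_0$ is an absolute constant. Let $n_j$ be the unit vector of the $y_1$-axis. Fix a non-zero $a\in C_0^\infty(-r_0,r_0)$, and fix $\chi\in C_0^\infty(\{|y|<r_0\})$ equal to one for $|y|\le r_0/2$. For $h<r_0/4$, let $\phi_h$ be a standard radial mollifier on $\R^2$ supported in $\{|y|\le h\}$, and put
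$$W=\phi_h*\frac{y_1}{2\pi|y|^2}.$$
Then $\Delta W=\partial_1\phi_h$ and $|W|\le1/(2\pi|y|)$, while $W=y_1/(2\pi|y|^2)$ for $|y|\ge h$. In particular,
$$\Lambda=\int a^2\chi^2W^2\,dy\,ds\to\infty\qquad\text{as }h\to0.$$
We fix $h$ so small that $\sigma_j=(t_j(P)/\Lambda)^{1/2}\le\varepsilon^2$ for all $j$ and $P$. In $Z_j$, define
$$w_P=\sigma_j\,a(s)\chi(y)W(y)\,e_j,\qquad R_P=\sigma_j\,a(s)\phi_h(y)\,(e_j\otimes n_j+n_j\otimes e_j),$$
and let both fields vanish elsewhere. The set $Y$ consists of the parts $|y|\le h$ of the cylinders.

The integral of $|w_P|^2$ over any cross-section of $Z_j$ is at most $c\sigma_j^2\Lambda\le c\varepsilon$, so \eqref{b1} holds. Since $|w_P|\le c\varepsilon^2/|y|$ in $Z_j$, estimate \eqref{b3} follows from Hardy's inequality $\|z/|y|\|_{3/2}\le3\|\nabla z\|_{3/2}$.

To prove \eqref{b2}, let $g=\dv(w_P\otimes w_P+R_P)-\Delta w_P$. The terms containing $\partial_1\phi_h$ cancel, and in $Z_j$ we find
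$$g=\sigma_j^2(a^2)'\chi^2W^2e_j+\sigma_ja'\phi_hn_j-\sigma_j\big(a''\chi W+2a\nabla\chi\cdot\nabla W+aW\Delta\chi\big)e_j .$$
Thus $|g|\le\mu_j(y)$ in $Z_j$, where $\int\mu_j\,dy\le c\varepsilon$. Integration in $s$ shows that the contribution of $Z_j$ to $|\nabla\Delta^{-1}g|$ is at most $c\int\mu_j(y')|y-y'|^{-1}dy'$. For $q=6/5$ and $q=3/2$, the norm of this function in $L_q(B(2))$ is at most $c\varepsilon$. Outside $B(2)$, we have $|\nabla\Delta^{-1}g|\le c\varepsilon|x|^{-3}$, because $\int g\,dx=0$. Also, $\dv w_P=\sigma_ja'\chi W$ in $Z_j$. Hence
$$\|\nabla\Delta^{-1}g\|_q+\|\dv w_P\|_q\le c\varepsilon,\qquad q=\tfrac65,\ \tfrac32 .$$
The field in \eqref{b2} equals $\mathbb P\Delta^{-1}g-\nabla\Delta^{-1}\dv w_P$ and tends to zero at infinity. Its gradient is bounded by $c\varepsilon$ in $L_{6/5}$ and in $L_{3/2}$, so \eqref{b2} follows from Sobolev's inequality.
\end{proof}

\subsection{A Fixed Point Problem on a Tree}\label{tree}

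We take $\varepsilon$ below a small absolute constant, apply Lemma \ref{block}, and set
$$M=1+H+\sup_P\|w_P\|_\infty^2 .$$
The last parameter to be chosen is a mesh size $\ell\in(0,h)$. The symbol $o(1)$ denotes quantities that tend to zero as $\ell\to0$ with $\varepsilon,h,M$ fixed, uniformly in everything else.

Let $Q_1,\dots,Q_N$ be the cubes of a grid of mesh $\ell$ that meet $Y$, and let $x_1,\dots,x_N$ be their centres. Put
$$\rho=H\ell^3/\varepsilon,\qquad L=\rho^{-1/2},\qquad B=B(L),\qquad \tau_i(x)=x_i+\rho x .$$
The balls $\tau_iB$ have radius $\rho^{1/2}$, which is less than $\ell/8$ for small $\ell$. They are therefore disjoint and lie in $B(1)$.

The cubes lie in six tubes of radius $3h$, so their union meets a ball of radius $2r$ in a set of volume at most $ch^2r$. Since $\rho\ell^{-3}h^2=c\varepsilon$, it follows that
\begin{equation}\label{count}
\rho\,\#\{i:|x_i-x|<r\}\le c\varepsilon r\quad(r\ge\ell),\qquad N\rho\le c\varepsilon\le\tfrac12 .
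\end{equation}
Comparison with an integral over the cubes gives
\begin{equation}\label{sum}
\varepsilon\rho\sum_{|x-x_i|\ge\ell/2}\frac1{|x-x_i|^2}\le cH\int_{B(1)}\frac{dx'}{|x-x'|^2}\le cM\la x^{-2}.
\end{equation}
If $x\notin\bigcup_i\tau_iB$, the final bound holds for the sum over all $i$. Indeed, at most one term has been omitted, and it does not exceed $\varepsilon\rho L^2=\varepsilon$.

For a finite word $\alpha=i_1\dots i_n$ in the letters $1,\dots,N$, let $|\alpha|=n$ and $\tau_\alpha=\tau_{i_1}\circ\dots\circ\tau_{i_n}$. Put $B_\alpha=B$ for non-empty $\alpha$, put $B_\emptyset=\R^3$, and let
$$A_\alpha=B_\alpha\setminus\bigcup_i\tau_iB .$$
Let $K\subset B(1)$ be the non-empty compact set with $K=\bigcup_i\tau_iK$. Its pieces are disjoint, so by \eqref{count} its dimension is
$$\kappa=\frac{\log N}{\log(1/\rho)}<1 .$$
The sets $\tau_\alpha A_\alpha$ form a partition of $\R^3\setminus K$.

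Our unknown is a family $(P_\alpha,F_\alpha)$ indexed by all words. Here $P_\alpha\in\mathbb S_0$, the function $F_\alpha:\R^3\to\mathbb S$ vanishes outside $A_\alpha$, and
\begin{equation}\label{X}
|P_\alpha|\le2\varepsilon,\qquad [F_\alpha]\le\varepsilon/4,\qquad |F_\alpha(x)|\le\varepsilon^{-1}M^2\la x^{-4}.
\end{equation}
Denote the set of such families by $\mathcal X$. We give it the product topology, using the weak topology of $L_{3/2}$ for each $F_\alpha$. Then $\mathcal X$ is convex, compact, and metrizable.

Given an element of $\mathcal X$, write $w_\alpha=w_{P_\alpha}$, $R_\alpha=R_{P_\alpha}$, and
$$G_\alpha=1_{A_\alpha}\,w_\alpha\otimes w_\alpha+F_\alpha .$$
By \eqref{b1}, \eqref{X}, and H\"older's inequality,
\begin{equation}\label{shell}
\|G_\alpha\|_1\le c\varepsilon,\qquad \int_{B(x,r)}|G_\alpha|\,dx'\le c\varepsilon r .
\end{equation}
We define our candidate $G$ for $u\otimes u$, and its magnifications $G^\alpha$, by
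$$G(\tau_\alpha x)=\rho^{-2|\alpha|}G_\alpha(x)\quad(x\in A_\alpha),\qquad G^\alpha(x)=\rho^{2|\alpha|}G(\tau_\alpha x)\quad(x\in\R^3).$$
Then $\int_{\tau_iB}G^\alpha dx=\rho\int_BG^{\alpha i}dx$ and
\begin{equation}\label{mass}
\int_{B_\alpha}|G^\alpha|\,dx\le c\varepsilon\sum_{n\ge0}(N\rho)^n\le c\varepsilon .
\end{equation}

The stress that the copy $\alpha$ actually produces is
$$m_\alpha=\Big(\int_{B_\alpha}G^\alpha dx\Big)^\circ .$$
The stress that it is required to produce is $S_\alpha$. Here $S_\emptyset\in\mathbb S_0$ is any fixed matrix with $0<|S_\emptyset|\le\varepsilon$, and
$$S_{\alpha i}=\frac1\rho\int_{Q_i}R_\alpha\,dx .$$
The choice of $\rho$ ensures that $|S_{\alpha i}|\le\varepsilon$. On $A_\alpha$, let
\begin{equation}\label{U}
U_\alpha(x)=TG^\alpha(x)+\rho\sum_ik(x-x_i)(S_{\alpha i}-m_{\alpha i}).
\end{equation}
We look for a fixed point of the map $\Phi:(P_\alpha,F_\alpha)\mapsto(\widehat P_\alpha,\widehat F_\alpha)$, where
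\begin{equation}\label{map}
\widehat P_\alpha=P_\alpha-m_\alpha+S_\alpha,\qquad \widehat F_\alpha=1_{A_\alpha}(U_\alpha\otimes U_\alpha-w_\alpha\otimes w_\alpha).
\end{equation}

\subsection{Main Estimate}

Let $z_\alpha=T(w_\alpha\otimes w_\alpha+R_\alpha+F_\alpha)-w_\alpha$. By \eqref{CZ} and \eqref{b2},
\begin{equation}\label{z}
\|z_\alpha\|_*\le c\varepsilon .
\end{equation}

\begin{lemma}\label{est}
For sufficiently small $\ell$, every element of $\mathcal X$, and every word $\alpha$,
\begin{gather}
|U_\alpha(x)|\le cM\la x^{-2}\qquad(x\in A_\alpha),\label{e1}\\
\|U_\alpha-w_\alpha-z_\alpha\|_{L_2(A_\alpha)}+\|U_\alpha-w_\alpha-z_\alpha\|_{L_3(A_\alpha)}=o(1).\label{e2}
\end{gather}
\end{lemma}

\begin{proof}
Put $V=\rho\sum_ik(x-x_i)S_{\alpha i}$. Then
\begin{equation}\label{dec}
U_\alpha=TG_\alpha+V+I_1+I_2=w_\alpha+z_\alpha+I_1+I_2+I_3+I_4,
\end{equation}
where
\begin{align*}
I_1&=\sum_i\Big(T(1_{\tau_iB}G^\alpha)-\rho\,k(x-x_i)m_{\alpha i}\Big),& I_2&=T(1_{\R^3\setminus B_\alpha}G^\alpha),\\
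I_3&=V-TR_\alpha,& I_4&=-T\big(1_{\bigcup_i\tau_iB}\,w_\alpha\otimes w_\alpha\big).
\end{align*}
Lemma \ref{pot}, applied separately to $w_\alpha\otimes w_\alpha$, $F_\alpha$, and $R_\alpha$, gives
\begin{equation}\label{own}
\int_{\R^3}\frac{|G_\alpha(x')|+|R_\alpha(x')|}{|x-x'|^2}dx'\le cM\la x^{-2}\qquad(x\in\R^3).
\end{equation}
By \eqref{sum}, we also have $|V|\le cM\la x^{-2}$ on $A_\alpha$.

\emph{Estimate of $I_1$.} For $x\in A_\alpha$, let $\xi=\tau_i^{-1}x$, so that $|\xi|\ge L$. Since $k$ annihilates the identity, the $i$th term of $I_1$ is
$$\frac1\rho\int_B\big(k(\xi-\xi')-k(\xi)\big)G^{\alpha i}(\xi')\,d\xi' .$$
By \eqref{mass}, the integral over $B(1)$ is at most $c\varepsilon|\xi|^{-3}$. In $B\setminus B(1)$, we have $G^{\alpha i}=F_{\alpha i}$ and use the pointwise bound in \eqref{X}. The part where $|\xi'|\le|\xi|/2$ is at most $c\varepsilon^{-1}M^2|\xi|^{-3}\log L$. The remaining part is at most $c\varepsilon^{-1}M^2|\xi|^{-3}$. So the $i$th term does not exceed
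$$c\varepsilon^{-1}M^2\,\frac{\log L}L\,\frac{\rho}{|x-x_i|^2},$$
and \eqref{sum} yields $|I_1|\le o(1)\la x^{-2}$ on $A_\alpha$.

\emph{Estimate of $I_2$.} Let
$$\eta_\alpha=\sup_{x\in B_\alpha}\int_{\R^3\setminus B_\alpha}\frac{|G^\alpha(x')|}{|x-x'|^2}dx',\qquad \eta_\emptyset=0 .$$
The complement of $\tau_iB$ consists of $A_\alpha$, the balls $\tau_jB$ with $j\ne i$, and $\R^3\setminus B_\alpha$. For $x\in\tau_iB$, the first set is handled by \eqref{own}. The balls are handled by \eqref{mass} and \eqref{sum}, because $|x-x_j|\ge\ell/2$ and $|x-x'|\ge|x-x_j|/2$ for $x'\in\tau_jB$. After rescaling, we obtain
$$\eta_{\alpha i}\le\rho(cM+\eta_\alpha).$$
By induction, $|I_2|\le cM\rho=cML^{-2}$ on $B$ for non-empty $\alpha$, while $I_2=0$ for the empty word. Consequently, $|I_2|\le cM\la x^{-2}$ on $A_\alpha$, and the norms of $I_2$ in $L_2(A_\alpha)$ and $L_3(A_\alpha)$ are at most $cML^{-1/2}$. The first equality in \eqref{dec} now gives \eqref{e1}.

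\emph{Estimate of $I_3$.} We have
$$I_3(x)=\sum_i\int_{Q_i}\big(k(x-x_i)-k(x-x')\big)R_\alpha(x')\,dx' .$$
By homogeneity, $\|k(\cdot-b)-k\|_{4/3}\le c|b|^{1/4}$, so $\|I_3\|_{4/3}\le cH\ell^{1/4}$. We already know that $|I_3|\le cM$ on $A_\alpha$. Hence $I_3$ is $o(1)$ in $L_2(A_\alpha)$ and in $L_3(A_\alpha)$.

\emph{Estimate of $I_4$.} The volume of $\bigcup_i\tau_iB$ is $cN\rho^{3/2}=o(1)$. Lemma \ref{pot} therefore gives $|I_4|\le o(1)\la x^{-2}$.

Since $\la x^{-2}\in L_2\cap L_3$, the four estimates prove \eqref{e2}.
\end{proof}

\subsection{Proof of (A)}\label{proofA}

We first check that $\Phi$ maps $\mathcal X$ into itself if $\varepsilon$, and then $\ell$, are small. From \eqref{b1}, \eqref{count}, and \eqref{mass},
$$|m_\alpha-P_\alpha|\le\|F_\alpha\|_1+cMN\rho^{3/2}+c\varepsilon N\rho\le\frac\varepsilon4+o(1)+c\varepsilon^2\le\varepsilon,$$
so $|\widehat P_\alpha|\le2\varepsilon$. By \eqref{e1},
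$$|\widehat F_\alpha|\le cM^2\la x^{-4}\le\varepsilon^{-1}M^2\la x^{-4}.$$
Next, $|\widehat F_\alpha|\le2|w_\alpha||U_\alpha-w_\alpha|+|U_\alpha-w_\alpha|^2$ on $A_\alpha$. Using \eqref{e2}, and then \eqref{b1}, \eqref{b3}, and \eqref{z}, we find
\begin{align*}
\|\widehat F_\alpha\|_1&\le2\|w_\alpha\|_2\|z_\alpha\|_2+\|z_\alpha\|_2^2+o(1)\le c\varepsilon^{3/2}+o(1),\\
\|\widehat F_\alpha\|_{3/2}&\le2\big\||w_\alpha||z_\alpha|\big\|_{3/2}+\|z_\alpha\|_3^2+o(1)\le c\varepsilon^2+o(1).
\end{align*}
Thus $[\widehat F_\alpha]\le\varepsilon/4$. We now fix $\ell$, requiring in addition that $M^2\ell^2\le\varepsilon$.

The map $\Phi$ is continuous. To see this, take a convergent sequence in $\mathcal X$ and a point $x\notin K$. For each word $\beta$, the contribution of $\tau_\beta A_\beta$ to $TG(x)$ converges, by weak convergence and the pointwise bound in \eqref{X}. For large $n$, the sets with $|\beta|\ge n$ stay at a fixed positive distance from $x$, and the integral of $|G|$ over them is at most $c\varepsilon2^{-n}$. Hence $TG(x)$ converges, and so does every $m_\alpha$. It follows that each $U_\alpha$ converges pointwise. By \eqref{e1} and dominated convergence, each $\widehat F_\alpha$ converges in $L_{3/2}$.

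The Schauder-Tychonoff theorem now gives a fixed point. At this point, \eqref{map} says that $m_\alpha=S_\alpha$ for all $\alpha$, and that $G_\alpha=U_\alpha\otimes U_\alpha$ on $A_\alpha$. In particular, the sum in \eqref{U} vanishes. The field $u=TG$ therefore satisfies
\begin{equation}\label{sol}
u(\tau_\alpha x)=\rho^{-|\alpha|}U_\alpha(x)\qquad(x\in A_\alpha),
\end{equation}
and $u\otimes u=G$ almost everywhere. So $u\in L_2$ solves \eqref{int} and is a weak solution. It is not zero, because
$$\Big(\int_{\R^3}u\otimes u\,dx\Big)^\circ=S_\emptyset\ne0 .$$

Since ${\rm dist}(\tau_\alpha x,K)\le\rho^{|\alpha|}\la x$, the bounds in (i) follow from \eqref{e1} and \eqref{sol}. Locally bounded weak solutions are smooth, so $u$ is smooth outside $K$.

For $p>3/2$, the same two formulae give
$$\int_{\R^3}|u|^pdx\le C\sum_{n\ge0}\big(N\rho^{3-p}\big)^n ,$$
and the series converges when $p<3-\kappa$. If also $p>2$, then $\nabla u\in L_{p/2}$ by \eqref{int} and the Calder\'on-Zygmund inequality. Interpolation between $u\in L_p$ and $\nabla u\in L_{p/2}$ gives $u\in\dot H^{p/2-1}$. This proves (ii).

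To prove (iii), take a ball $D=B(x_0,r)$. Put $r_j=r\rho^{-j}$, and let $n\ge0$ be the first index with $r_n\ge\ell/4$. The balls $\tau_iB$ are more than $\ell/2$ apart. By induction, for each $j\le n$ the ball $D$ meets $\tau_\alpha B_\alpha$ for at most one word $\alpha$ of length $j$.

For $j<n$, the corresponding set $\tau_\alpha A_\alpha$ contributes at most $cM^2r_j^2r$ to $\int_D|u|^2dx$, by \eqref{e1}. For $j=n$, it contributes at most $c\varepsilon r$, by \eqref{shell}. The rest of $D$ lies in the balls $\tau_{\alpha i}B$ with $|\alpha|=n$. By \eqref{count}, at most $c\varepsilon r_n/\rho$ of them meet $D$, and by \eqref{mass} each contributes at most $c\varepsilon\rho^{n+1}$. Altogether,
\begin{equation}\label{morrey}
\frac1r\int_D|u|^2dx\le c\varepsilon+c\sum_{j<n}M^2r_j^2\le c\varepsilon+cM^2\ell^2\le c\varepsilon .
\end{equation}

Finally, for any vector field $v\in L_2$, let $d(v)_{ij}=\Delta^{-1}(v_{i,j}-v_{j,i})$. This tensor is skew symmetric, and $u=\dv d(u)$. The part of $v$ in $B(x_0,2r)$ produces a potential whose mean modulus over $B(x_0,r)$ is at most $cr^{-2}\int_{B(x_0,2r)}|v|\,dx\le cE(v)^{1/2}$. The potential of the remaining part has gradient at most $cE(v)^{1/2}/r$ in $B(x_0,r)$. Hence
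\begin{equation}\label{bmo}
\|d(v)\|_{BMO}\le cE(v)^{1/2}.
\end{equation}
Estimates \eqref{morrey} and \eqref{bmo} give (iii) for small $\varepsilon$.

\subsection{Proof of (B)}

Put $q=p/2\in(1,3)$. The field $u-T(u\otimes u)$ solves the homogeneous Stokes system and belongs to $L_p+L_{3q/(3-q)}$, so it is zero. Thus $\nabla u\in L_q$.

For skew symmetric $b$ and $1<s<\infty$, the div-curl estimate of \cite{CLMS} and the duality of $\mathcal H^1$ and $BMO$ give
\begin{equation}\label{clms}
\Big|\int_{\R^3}b_{jm}v_{i,m}\varphi_{i,j}\,dx\Big|\le c(s)\|b\|_{BMO}\|\nabla v\|_s\|\nabla\varphi\|_{s/(s-1)} .
\end{equation}
Under either hypothesis of (B), we can write $u=\dv(b+b')$, where both tensors are skew symmetric, $b'\in C_0^\infty$, and $\|b\|_{BMO}$ is below a small constant depending only on $p$. Integration by parts in \eqref{weak} yields
$$\int_{\R^3}\big(\nabla u:\nabla\varphi+b_{jm}u_{i,m}\varphi_{i,j}\big)dx=\int_{\R^3}u\otimes\dv b':\nabla\varphi\,dx .$$
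It is justified by mollification, since $u\in L_{2,\rm loc}$, $\nabla u\in L_q$, and $b$ is locally integrable to every power.

We regard this as a linear problem for $u$, with datum $u\otimes\dv b'\in L_q\cap L_2$. By \eqref{clms}, its operator is a small perturbation of the Stokes operator in the homogeneous spaces $\dot W^1_s$ for both $s=q$ and $s=2$. The unique solution in $\dot W^1_q$ is given by a Neumann series, which converges in $\dot W^1_2$ as well. Hence $\nabla u\in L_2$. So $u$ is a smooth solution in $L_6\cap BMO^{-1}$, and it vanishes by the theorem of \cite{Seregin} quoted in the Introduction.

\subsection{Proof of (C)}

We repeat the construction with parameters that depend on the length $n$ of the word. Apply Lemma \ref{block} with $\varepsilon_n=2^{-n}\varepsilon$ to obtain $h_n$, $H_n$, and $M_n$, and enlarge the numbers $M_n$ so that they increase with $n$. All these quantities are fixed before any mesh is chosen. For words of length $n$, use a mesh $\ell_n$ and put
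$$\rho_n=H_n\ell_n^3/\varepsilon_{n+1},\qquad B_{\alpha i}=B(\rho_n^{-1/2}).$$
Then $|S_{\alpha i}|\le\varepsilon_{n+1}$, and $\tau_\alpha$ has ratio $\rho_0\cdots\rho_{n-1}$ in place of $\rho^n$. In \eqref{X}, we use $\varepsilon_n$ and $M_n$. The limit set $K$ of the nested balls is compact and has measure zero.

Since $\varepsilon_n=2\varepsilon_{n+1}$, estimates \eqref{count}--\eqref{mass}, \eqref{z}, and \eqref{own} hold for words of length $n$ with $\varepsilon_n$, $M_n$, and absolute constants. In Lemma \ref{est}, the recursion becomes $\eta_{\alpha i}\le\rho_n(cM_n+\eta_\alpha)$, so $|I_2|\le cM_n\rho_{n-1}$ when $|\alpha|=n\ge1$. Its contribution to \eqref{e2} is small when $\ell_{n-1}$ is small. The bound for $I_1$ involves $\varepsilon_{n+1}$ and $M_{n+1}$, which are already fixed. That term and all other $o(1)$ terms are small when $\ell_n$ is small.

Thus each $\ell_n$ has to satisfy finitely many smallness conditions, none of which involves the other meshes. We add the condition $M_n^2\ell_n^2\le\varepsilon_n$. The fixed point argument of Section \ref{proofA} then gives a non-zero weak solution $u\in L_2$.

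For a ball of radius $r$, put $r_j=r/(\rho_0\cdots\rho_{j-1})$, and let $n$ be the first index with $r_n\ge\ell_n/4$. The proof of \eqref{morrey} gives
$$\frac1r\int_{B(x_0,r)}|u|^2dx\le c\varepsilon_n+c\sum_{j<n}M_j^2r_j^2 .$$
The $j$th summand is at most $\varepsilon_j$, so $E(u)\le c\varepsilon$ and (iii) follows. Moreover, as $r\to0$, we have $n\to\infty$ and each summand tends to zero. The left hand side therefore tends to zero uniformly in $x_0$.

Let $u^\lambda$ equal $u$ where $|u|\le\lambda$ and $|x|\le\lambda$, and zero elsewhere. Then $E(u-u^\lambda)\to0$ as $\lambda\to\infty$: small balls are controlled by the preceding paragraph, and the others by $\|u-u^\lambda\|_2\to0$. By \eqref{bmo}, $d(u^\lambda)\to d(u)$ in $BMO$. Each $d(u^\lambda)$ is continuous and tends to zero at infinity, so it lies in the closure of $C_0^\infty$. Hence $u\in VMO^{-1}$, and Theorem \ref{main} is proved.

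\end{document}
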